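\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[$L^2$-kernels of elliptic operators]{Approximation and integrality for $L^2$-kernels of elliptic operators}
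\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atiyah attached a real number, the $\Gamma$-dimension of the $L^2$-kernel, to an elliptic operator on a closed manifold and a Galois covering with group $\Gamma$. We prove two results on this number for arbitrary elliptic differential operators. If $\Gamma$ virtually embeds in a right-angled Artin group, it is the limit of the normalized dimensions of the kernels on finite coverings. If $\Gamma$ embeds in a right-angled Artin group, or is torsion-free and virtually compact special, it is an integer. This applies to free groups, surface groups and fundamental groups of hyperbolic $3$-manifolds of finite volume, and in particular to the $L^2$-Hodge numbers of coverings with these groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\wt M\to M$ be a Galois covering of a closed manifold with group $\Gamma$, and let $D$ be an elliptic differential operator on $M$. In \cite{At} Atiyah measured the space of square integrable solutions of the lifted operator by a real number, its $\Gamma$-dimension. By his index theorem the numbers for $D$ and $D^*$ differ by an integer. In the case of harmonic forms he asked about the individual numbers. This question became the Atiyah conjecture on $L^2$-Betti numbers. Its companion is the question whether these numbers are limits of their counterparts on finite coverings, which was answered by L\"uck \cite{Lu1}.

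Both questions make sense for every $D$, but the existing theory is tied to harmonic forms. By Dodziuk's theorem \cite{Do} these are computed by a finite matrix over $\Z[\Gamma]$. For such matrices integrality was proved by Linnell for free groups \cite{Li}, by Linnell, Okun and Schick for right-angled Artin groups \cite{LOS}, and by Schreve for torsion-free virtually compact special groups \cite{Sc}. No such matrix is available for Dolbeault cohomology, for harmonic spinors, or for an eigenspace of a Schr\"odinger operator. Floquet theory handles abelian coverings (see \cite{Ku}), and vanishing theorems or homogeneity handle particular operators. For general $D$ we know of no earlier positive answer to either question for a group which is not virtually abelian, not even for the free group on two generators.

We answer both questions for all elliptic differential operators and a large class of groups.

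Approximation holds as soon as a subgroup of finite index in $\Gamma$ embeds in a right-angled Artin group (Theorem \ref{approx}). The upper bound, known as Kazhdan's inequality, is true for all groups. The lower bound usually comes from the integrality of determinants, which is missing here. We replace it by an inequality valid at each finite level: if $\Gamma$ itself embeds in a right-angled Artin group, then the $L^2$-kernel is at most as large as the normalized kernel of $D$ twisted by any finite dimensional unitary representation of $\Gamma$.

Integrality holds for subgroups of right-angled Artin groups and for torsion-free virtually compact special groups (Theorem \ref{integral}). By the work of Agol and Wise the second class contains the fundamental groups of all hyperbolic $3$-manifolds of finite volume. Corollaries \ref{hodge} and \ref{eigen} spell out the consequences for $L^2$-Hodge numbers and for the point spectrum of periodic operators. We make no claim about arbitrary torsion-free groups.

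Several ingredients have predecessors for finite matrices. The commutator with the projection onto a half-tree comes from the Fredholm module in Linnell's proof \cite{Li}. Placing such a commutator between the projections onto a kernel and a cokernel is an idea from free probability, see Charlesworth and Shlyakhtenko \cite{CS} and Mai, Speicher and Yin \cite{MSY}. That free unitaries minimize kernels is a theme of \cite{ACSY}, and for matrices over the group ring our inequality is a form of the universality proved by Jaikin-Zapirain \cite{JZ}. What we add is a version of this argument relative to an infinite edge group and with infinite dimensional coefficients, in which an index takes the place of a count of dimensions. The passage to torsion-free quotients follows Linnell and Schick \cite{LS} and Schreve \cite{Sc}. We need these quotients to be virtually abelian, as are the ones arising from Agol's towers in \cite{Ag1}.

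Section \ref{review} fixes notation and states the results quoted from the literature. Section \ref{secapprox} contains the approximation theorem, and Section \ref{secint} deduces integrality from it.

\section{Review of dimensions and special groups}\label{review}

All Hilbert spaces are complex and separable, and $\Gamma$ is a finitely generated group.

\subsection{Von Neumann dimension}\label{secdim}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For a Hilbert space $H$ the algebra $B(H)\vt\cM$ acts on $H\otimes L^2(\cM)$. A \emph{module} is the image of a projection $p$ in this algebra, and its \emph{dimension} is $(\Tr\otimes\tau)(p)\in[0,\infty]$. Morphisms are bounded operators commuting with the right action of $\cM$. We use the following standard facts, see \cite[Chapter 1]{Lu2}.
\begin{itemize}
\item The dimension is additive, and it vanishes only on the zero module.
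\item An injective morphism with dense image preserves the dimension.
\item The dimension is constant along a norm continuous path of projections, since nearby projections are unitarily equivalent.
\end{itemize}

\begin{defn}
A \emph{tracial representation} of $\Gamma$ is a homomorphism $\pi$ from $\Gamma$ to the unitary group of some $(\cM,\tau)$. Its \emph{character} is $\tau\circ\pi$.
\end{defn}

\begin{example}\label{reps}
\begin{enumerate}
\item For a quotient $Q$ of $\Gamma$ we have the left regular representation $\lambda_Q$ with values in the group von Neumann algebra $L(Q)$. Its character is the indicator function of the kernel of $\Gamma\to Q$. We write $\dim_Q$ for the corresponding dimension.
\item A unitary representation $\rho$ on a finite dimensional space $V$ is tracial, with $\cM=\End(V)$ and the normalized trace. Thus all characters take the value $1$ at the identity.
\end{enumerate}
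\end{example}

Let $\Lambda\subseteq\Gamma$ be a subgroup and let $J$ be the orthogonal projection of $H\otimes\ell^2(\Gamma)$ onto $H\otimes\ell^2(\Lambda)$. Restriction of Fourier coefficients to $\Lambda$ defines a faithful conditional expectation
\[ \mathbb E:B(H)\vt L(\Gamma)\longrightarrow B(H)\vt L(\Lambda). \]
It satisfies $JxJ=\mathbb E(x)J$, and the map $y\mapsto yJ$ is injective on $B(H)\vt L(\Lambda)$.

\subsection{Elliptic operators on coverings}\label{secell}

Let $M$ be a closed Riemannian manifold and $\wt M\to M$ a Galois covering with group $\Gamma$. Let $D$ be an elliptic differential operator of order $m\geq1$, with smooth coefficients, between Hermitian vector bundles $E$ and $E'$ on $M$.

\begin{defn}
For a quotient $Q=\Gamma/K$ let $\nu(D,\lambda_Q)$ be the $Q$-dimension of the space of square integrable solutions of the lift of $D$ to $K\backslash\wt M$. For a finite dimensional unitary representation $\rho$ let $D_\rho$ be $D$ twisted by the associated flat bundle, and put
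\[ \nu(D,\rho):=\frac{\dim_\C\ker D_\rho}{\dim\rho}. \]
\end{defn}

For finite $Q$ the two definitions agree. The number studied by Atiyah is $\nu(D,\lambda_\Gamma)$.

\subsection{Right-angled Artin groups and special groups}

The \emph{right-angled Artin group} $A$ of a finite graph has one generator for each vertex, subject to the relations that adjacent generators commute. It is residually finite. Let $t$ be a vertex, let $A_1$ be the subgroup generated by the other vertices, and let $\Lambda\subseteq A_1$ be generated by the neighbours of $t$. Then $A_1$ is again a right-angled Artin group, and $A$ is the HNN extension
\begin{equation}\label{hnn}
A=\langle A_1,t\mid tg=gt\text{ for }g\in\Lambda\rangle .
\end{equation}
We write $r:A\to A_1$ for the retraction with $r(t)=1$. The Bass--Serre tree of \eqref{hnn} has vertex set $A/A_1$ and edge set $A/\Lambda$, where $g\Lambda$ joins $gA_1$ to $gt^{-1}A_1$.

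A group is \emph{virtually compact special} if a subgroup of finite index is the fundamental group of a compact special cube complex in the sense of \cite{HW}. Only the following properties will be used.

\begin{thm}[{\cite{HW}, \cite[Section 3]{MZ}, \cite{Sc}}]\label{special}
Let $\Gamma$ be virtually compact special.
\begin{enumerate}
\item Some subgroup of finite index in $\Gamma$ is a retract of a subgroup of finite index in a right-angled Artin group.
\item $\Gamma$ is good in the sense of Serre: $\Gamma$ and its profinite completion $\wh\Gamma$ have the same cohomology with coefficients in finite modules.
\end{enumerate}
\end{thm}

If such a $\Gamma$ is torsion-free, then it has finite cohomological dimension. By (2) so has $\wh\Gamma$, and therefore $\wh\Gamma$ is torsion-free.

\begin{example}
Free groups and free abelian groups of finite rank, and their finite products, are right-angled Artin groups. Word hyperbolic groups acting properly and cocompactly on CAT(0) cube complexes are virtually compact special \cite{Ag2}. So are the fundamental groups of closed surfaces and of hyperbolic $3$-manifolds of finite volume \cite{Ag2,Wi}.
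\end{example}

\subsection{Two results used for virtually abelian groups}

\begin{thm}[Frisch \cite{Fr}]\label{frisch}
The ring of complex valued real analytic functions on a compact real analytic manifold is noetherian.
\end{thm}

The next statement combines the Baum--Connes conjecture for amenable groups \cite{HK} with Atiyah's index theorem.

\begin{thm}[{see \cite[Section 6.3]{Va}}]\label{bc}
Let $Q$ be a countable torsion-free amenable group. Then every idempotent matrix over $C^*_r(Q)$ has integral trace.
\end{thm}

\section{An approximation theorem for elliptic operators}\label{secapprox}

\subsection{Results}

We keep $M$, $\wt M$, $\Gamma$ and $D$ as in Section \ref{secell}.

\begin{thm}\label{approx}
\begin{enumerate}
\item If $\Gamma$ embeds in a right-angled Artin group, then
\[ \nu(D,\lambda_\Gamma)\leq\nu(D,\rho) \]
for every finite dimensional unitary representation $\rho$ of $\Gamma$.
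\item Let $\Gamma_0\subseteq\Gamma$ be a subgroup of finite index which embeds in a right-angled Artin group. If $K\subseteq\Gamma_0$ is normal in $\Gamma$ and $\Gamma/K$ is residually finite, then
\[ \nu(D,\lambda_\Gamma)\leq\nu(D,\lambda_{\Gamma/K}). \]
\item Assume that such a $\Gamma_0$ exists. Let $\rho_n$ be finite dimensional unitary representations of $\Gamma$ whose characters tend to $0$ at every $g\neq1$. Then
\[ \lim_{n\to\infty}\nu(D,\rho_n)=\nu(D,\lambda_\Gamma). \]
\end{enumerate}
\end{thm}

In particular, let $\Gamma_n$ be a decreasing sequence of normal subgroups of finite index with trivial intersection, and let $D_n$ be the lift of $D$ to $\Gamma_n\backslash\wt M$. Then (3) gives
\[ \lim_{n\to\infty}\frac{\dim_\C\ker D_n}{[\Gamma:\Gamma_n]}=\nu(D,\lambda_\Gamma). \]

\subsection{Two examples}

The distinction between $\Gamma$ and $\Gamma_0$ in the theorem is necessary.

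\begin{example}
Let $M$ be the connected sum of two closed hyperbolic homology $3$-spheres and let $D$ be the Laplacian on $1$-forms. The group $\Gamma=\pi_1(M)$ is torsion-free and virtually compact special. As it is a free product of two infinite groups, we have $\nu(D,\lambda_\Gamma)\geq1$, whereas $\ker D=0$. So (1) fails for this group.
\end{example}

We will reduce $D$ to a finite matrix whose entries are rapidly decreasing functions on $\Gamma$. Rapid decrease alone, however, implies neither the inequality nor integrality.

\begin{example}
Let $\Gamma=\Z$ and let $f$ be a smooth function on the circle whose zero set is an arc not containing $1$. Convolution with the Fourier coefficients of $f$ has a kernel whose $\Z$-dimension is the normalized length of the arc. In the trivial representation the same element is invertible.
\end{example}

\subsection{Admissible operators}

\begin{defn}
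An \emph{admissible operator} over $\Gamma$ is a finite sum
\[ T=1+\sum_iK_i\otimes g_i\in B(H)\otimes\C[\Gamma], \]
where $H$ is a Hilbert space, the $K_i$ are compact and $g_i\in\Gamma$. For a tracial representation $\pi$ we put
\[ T_\pi:=1+\sum_iK_i\otimes\pi(g_i)\in B(H)\vt\cM,\qquad \nu(T,\pi):=\dim\ker T_\pi. \]
\end{defn}

\begin{lemma}\label{reduction}
There is an admissible operator $T$ over $\Gamma$ with $\nu(T,\pi)=\nu(D,\pi)$ for all $\pi$ as in Example \ref{reps}.
\end{lemma}

\begin{proof}
Put $\Delta=D^*D$ and let $W$ be the Sobolev space of sections of $E$ of order $2m$. Choose a finite open cover $(U_j)$ of $M$, trivializations of $\wt M$ over the $U_j$, and real functions $\varphi_j\in C_c^\infty(U_j)$ with $\sum\varphi_j^2=1$. Put
\[ G_j:=\varphi_j(\Delta+1)^{-1}\varphi_j,\qquad
R_j:=G_j\Delta-\varphi_j^2=-\varphi_j(\Delta+1)^{-1}\bigl(\varphi_j+[\Delta,\varphi_j]\bigr). \]
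The operator $R_j$ has order at most $-1$, so it is compact on $W$. Moreover $R_j=\psi_jR_j\psi_j$ for any $\psi_j\in C_c^\infty(U_j)$ equal to $1$ near the support of $\varphi_j$.

Let $\cH=L^2(\cM)$ and consider the flat bundle with fibre $\cH$ defined by $\pi$. Let $W_\pi$ be the Sobolev space of order $2m$ of sections of its tensor product with $E$, and let $\Delta_\pi$ be the twisted operator. By elliptic regularity and integration by parts, $\nu(D,\pi)$ is the dimension of the kernel of $\Delta_\pi$ on $W_\pi$.

Using the trivialization over $U_j$, we let $G_j$ and $R_j$ act on twisted sections. Write $G_\pi$ and $R_\pi$ for their sums over $j$. Then $G_\pi\Delta_\pi=1+R_\pi$ on $W_\pi$. For a square integrable section $v$ we have
\[ \langle G_\pi v,v\rangle=\sum_j\|(\Delta+1)^{-1/2}\varphi_jv\|^2, \]
which vanishes only for $v=0$. Hence $\ker\Delta_\pi=\ker(1+R_\pi)$.

Put $H=\bigoplus_jW$. The trivializations define bounded maps
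\[ \alpha:W_\pi\to H\otimes\cH,\ u\mapsto(\varphi_ju)_j,\qquad
\beta:H\otimes\cH\to W_\pi,\ (v_j)_j\mapsto\sum_j\varphi_jv_j. \]
They commute with the right action of $\cM$ and satisfy $\beta\alpha=1$. It follows that $\alpha$ maps $\ker(1+R_\pi)$ isomorphically onto $\ker(1+\alpha R_\pi\beta)$. The transition functions of the covering are locally constant, so they take finitely many values on the supports of the functions $\psi_j\varphi_k$. Therefore $\alpha R_\pi\beta=\sum K_i\otimes\pi(g_i)$, with finitely many compact operators $K_i$ and elements $g_i$ which do not depend on $\pi$.
\end{proof}

By compactness, for every admissible $T$ there is an orthogonal decomposition $H=H_0\oplus H_1$ such that
\begin{equation}\label{small}
\dim_\C H_1<\infty,\qquad \sum_i\|K_i|_{H_0}\|\leq\tfrac12 .
\end{equation}
Let $|g|$ be the word length on $\Gamma$. We denote by $\cO(\Gamma)\subseteq\ell^1(\Gamma)$ the convolution algebra of those $f$ for which $\sum_g|f(g)|e^{\varepsilon|g|}$ is finite for some $\varepsilon>0$.

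\begin{lemma}\label{schur}
Let $T$ be admissible.
\begin{enumerate}
\item There is a square matrix $a$ over $\cO(\Gamma)$ with $\nu(T,\pi)=\dim\ker\pi(a)$ for all tracial representations $\pi$.
\item $\nu(T,\pi)$ is finite and depends only on the character of $\pi$.
\item If the characters of $\pi_n$ converge pointwise to the character of $\pi$, then $\limsup_n\nu(T,\pi_n)\leq\nu(T,\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T$ in blocks $T_{jk}$ with respect to a decomposition as in \eqref{small}. The Neumann series for $T_{00}^{-1}$ converges in the $\ell^1$-norm with weight $e^{\varepsilon|g|}$ as soon as $e^{\varepsilon|g_i|}<2$ for all $i$. Hence
\[ a:=T_{11}-T_{10}T_{00}^{-1}T_{01} \]
lies in $\End(H_1)\otimes\cO(\Gamma)$. The projection to $H_1$ identifies $\ker T_\pi$ with $\ker\pi(a)$, which gives (1).

Choose $c>\|a\|_{\ell^1}^2$ and extend the character $\chi$ of $\pi$ linearly to $\ell^1(\Gamma)$. By the spectral theorem
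\[ \nu(T,\pi)=\inf_{k\geq1}\ (\Tr\otimes\chi)\bigl((1-c^{-1}a^*a)^k\bigr). \]
This shows (2). Characters are bounded by $1$, so by dominated convergence each term on the right is continuous under pointwise convergence of $\chi$. This shows (3).
\end{proof}

\subsection{Removing one generator}

The next proposition is the main step. It is proved for $T$ itself, because the matrix $a$ no longer has finite support.

\begin{prop}\label{key}
Let $A$, $A_1$ and $r$ be as in \eqref{hnn}, and let $T$ be admissible over $A$. Then
\[ \nu(T,\lambda_A)\leq\nu(T,\lambda_{A_1}\circ r). \]
\end{prop}

\begin{rem}
The plan is to find a pair of modules between which $T$ has its full kernel and no cokernel, so that the dimension of the kernel becomes an index. The modules are defined without using $t$. We can then move $t$ to $1$ without changing the index.
\end{rem}

\begin{proof}
\emph{Step 1: Linearization.} We use Higman's trick. Every compact operator is a product of two compact operators. If $T=T'+K'K''\otimes g'g''$ with $T'$ admissible and $K'$, $K''$ compact, then
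\[ \begin{pmatrix}T'&K'\otimes g'\\-K''\otimes g''&1\end{pmatrix} \]
is admissible, and in every representation the first projection identifies its kernel with the kernel of $T$. Write each $g_i$ as a word in $A_1\cup\{t,t^{-1}\}$. After finitely many such replacements we have
\[ T=1+K_0+K_+\otimes t+K_-\otimes t^{-1}, \]
where $K_\pm$ are compact and $1+K_0$ is admissible over $A_1$. We make one more replacement, with $K_-=K'K''$, $g'=1$ and $g''=t^{-1}$, and again call the enlarged Hilbert space $H$. For a unitary $u\in L(A)$ put
\[ T(u):=\begin{pmatrix}1&0\\0&u\end{pmatrix}
\begin{pmatrix}1+K_0+K_+\otimes u&K'\\-K''\otimes u^{-1}&1\end{pmatrix}=B+Cu. \]
Here $B$ and $C$ lie in $B(H)\otimes\C[A_1]$ and do not depend on $u$. All operators act on $H\otimes\ell^2(A)$, and dimensions are taken over $A$. By Lemma \ref{schur}(2) the proposition amounts to
\[ \dim\ker T(t)\leq\dim\ker T(1). \]

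\emph{Step 2: The two modules.} Let $p$ be the projection onto $\ker T(t)$, and let $\mathbb E$ and $J$ be as in Section \ref{secdim} for $\Lambda\subseteq A$. Let $e\in B(H)\vt L(\Lambda)$ be the support projection of $\mathbb E(p)$. Then $\mathbb E((1-e)p(1-e))=0$, so $p\leq e$ by faithfulness. Put
\[ \cX:=\operatorname{im}(e),\qquad \cY:=\overline{B\cX+C\cX}. \]
If a unitary $u\in L(A)$ commutes with $\Lambda$, then it commutes with $e$. Hence $u\cX=\cX$ and $T(u)\cX\subseteq\cY$. This applies to $u=t$.

\emph{Step 3: $T(t)\cX$ is dense in $\cY$.} Delete the edge $\Lambda$ from the Bass--Serre tree. Let $\Omega$ be the set of $g\in A$ for which the vertex $g^{-1}A_1$ lies in the same component as the vertex $A_1$. Clearly $A_1\Omega=\Omega$. The vertices $g^{-1}A_1$ and $(tg)^{-1}A_1$ are the ends of the edge $g^{-1}\Lambda$. They lie in different components exactly when $g\in\Lambda$, and in that case $g\in\Omega$. Thus
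\[ 1_\Omega(g)-1_\Omega(tg)=1_\Lambda(g). \]
So the projection $P$ onto $H\otimes\ell^2(\Omega)$ commutes with $B(H)\vt L(A_1)$ and satisfies $tP-Pt=tJ$. For $S:=T(t)e=Be+Cet$ we obtain
\begin{equation}\label{comm}
SP-PS=CetJ .
\end{equation}

Let $q\in B(H)\vt L(A)$ be the projection onto the orthogonal complement of $T(t)\cX$ in $\cY$. Then $qS=0$ and $Sp=0$. Put $x:=qCet$. Multiplying \eqref{comm} by $q$ on the left and by $p$ on the right gives $xJp=0$. Therefore
\[ \mathbb E(x^*x)\,\mathbb E(p)\,J=Jx^*xJpJ=0, \]
and so $\mathbb E(x^*x)\mathbb E(p)=0$. By the definition of $e$ this means $\mathbb E(x^*x)e=0$. Since $x=xe$, we get $\mathbb E(x^*x)=0$, hence $x=0$. Thus $qCe=0$, and then also $qBe=qS-qCet=0$. So $q$ vanishes on $\cY$, which contains its image. This proves $q=0$.

\emph{Step 4: Deformation.} By the Borel functional calculus $t=\exp(i\theta)$ with a bounded self-adjoint $\theta$ in the von Neumann algebra generated by $t$. The unitaries $u_s=\exp(is\theta)$, $0\leq s\leq1$, commute with $\Lambda$. Hence
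\[ T_s:=T(u_s)|_\cX:\cX\longrightarrow\cY \]
is a norm continuous family of morphisms.

Choose $H=H_0\oplus H_1$ as in \eqref{small} for the compact coefficients of the second factor in the definition of $T(u)$. The first factor is unitary, so $\|T(u)v\|\geq\frac12\|v\|$ for all $u$ and all $v\in H_0\otimes\ell^2(A)$. Put
\[ \cX_0:=\cX\cap\bigl(H_0\otimes\ell^2(A)\bigr),\qquad \cX_1:=\cX\ominus\cX_0. \]
The module $\cX_1$ injects into $H_1\otimes\ell^2(A)$, so it has finite dimension. As $T_s$ is uniformly bounded below on $\cX_0$, the module $T_s\cX_0$ is closed and the projection onto it is norm continuous in $s$. Therefore the dimension $c$ of
\[ \cC_s:=\cY\ominus T_s\cX_0 \]
does not depend on $s$.

Let $\Phi_s:\cX_1\to\cC_s$ be $T_s$ followed by the orthogonal projection. The projection $\cX\to\cX_1$ maps $\ker T_s$ bijectively onto $\ker\Phi_s$. By Step 3 the map $\Phi_1$ has dense image, and by Step 2 we have $\ker T_1=\ker T(t)$. Hence $c$ is finite and
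\[ \dim\ker T(t)=\dim\cX_1-c\leq\dim\ker\Phi_0\leq\dim\ker T(1). \qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{approx}}

By Lemma \ref{reduction} it suffices to prove the three statements for every admissible operator $T=1+\sum K_i\otimes g_i$ in place of $D$.

\begin{proof}[Proof of (1)]
Let $\Gamma\subseteq A$ with $A$ a right-angled Artin group, and regard $T$ as an operator over $A$. By Lemma \ref{schur}(2) we have $\nu(T,\lambda_\Gamma)=\nu(T,\lambda_A)$. The image of $T$ under $r$ is admissible over $A_1$. So Proposition \ref{key} and induction on the number of vertices give
\begin{equation}\label{trivial}
\nu(T,\lambda_\Gamma)\leq\dim_\C\ker\Bigl(1+\sum K_i\Bigr).
\end{equation}
Now apply \eqref{trivial} to the admissible operator
\[ T^\rho:=1+\sum\bigl(K_i\otimes\rho(g_i)\bigr)\otimes g_i \]
over $\Gamma$. This does not require $\rho$ to extend to $A$. The right hand side becomes $\dim\rho\cdot\nu(T,\rho)$ and the left hand side becomes $\dim\rho\cdot\nu(T,\rho\otimes\lambda_\Gamma)$. The representations $\rho\otimes\lambda_\Gamma$ and $\lambda_\Gamma$ have the same character, and (1) follows.
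\end{proof}

\begin{proof}[Proof of (2)]
Let $d=[\Gamma:\Gamma_0]$. A choice of coset representatives embeds $\Gamma$ in the monomial $d\times d$ matrices over $\Gamma_0$. This turns $T$ into an admissible operator $T^0$ over $\Gamma_0$ on $H\otimes\C^d$, with
\[ \nu(T^0,\sigma)=d\cdot\nu(T,\Ind\sigma) \]
for every tracial representation $\sigma$ of $\Gamma_0$. The character of $\Ind\lambda_{\Gamma_0}$ is that of $\lambda_\Gamma$. So (1) for $T^0$ gives
\begin{equation}\label{induced}
\nu(T,\lambda_\Gamma)\leq\nu(T,\Ind\sigma)
\end{equation}
for all finite dimensional unitary representations $\sigma$ of $\Gamma_0$.

Choose a decreasing sequence of normal subgroups $N_j$ of finite index in $\Gamma$, contained in $\Gamma_0$ and with intersection $K$. Each $\lambda_{\Gamma/N_j}$ is induced from $\Gamma_0$. By \eqref{induced} and Lemma \ref{schur}(3)
\[ \nu(T,\lambda_\Gamma)\leq\limsup_j\nu(T,\lambda_{\Gamma/N_j})\leq\nu(T,\lambda_{\Gamma/K}). \qedhere \]
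\end{proof}

\begin{proof}[Proof of (3)]
Put $\nu=\nu(T,\lambda_\Gamma)$. Lemma \ref{schur}(3) gives $\limsup\nu(T,\rho_n)\leq\nu$. If $d=1$, the lower bound is (1). Otherwise write $\C[\Gamma/\Gamma_0]=\C\oplus\eta$. The representation $\rho_n\otimes\C[\Gamma/\Gamma_0]$ is induced from $\Gamma_0$, so \eqref{induced} yields
\[ d\,\nu\leq\nu(T,\rho_n)+(d-1)\,\nu(T,\rho_n\otimes\eta). \]
The characters of $\rho_n\otimes\eta$ also converge to that of $\lambda_\Gamma$. Hence $\limsup\nu(T,\rho_n\otimes\eta)\leq\nu$, and we conclude $\liminf\nu(T,\rho_n)\geq\nu$.
\end{proof}

\section{Integrality for special groups}\label{secint}

\subsection{Results}

We keep the notation of Section \ref{secell}.

\begin{thm}\label{integral}
Assume that
\begin{itemize}
\item[a)] $\Gamma$ embeds in a right-angled Artin group, or
\item[b)] $\Gamma$ is torsion-free and virtually compact special.
\end{itemize}
Then $\nu(D,\lambda_\Gamma)$ is an integer for every elliptic differential operator $D$. Moreover, there are a normal subgroup $N\subseteq\Gamma$ of finite index and a one-dimensional unitary representation $\xi$ of $N$ such that
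\[ \nu(D,\lambda_\Gamma)=\nu(D,\Ind_N^\Gamma\xi). \]
\end{thm}

\begin{rem}
\begin{enumerate}
\item In case a), the two theorems together say that $\nu(D,\lambda_\Gamma)$ is the minimum of $\nu(D,\rho)$ over all finite dimensional unitary $\rho$.
\item If $\Gamma$ has a subgroup of index $d$ satisfying a) or b), then $\nu(D,\lambda_\Gamma)\in\frac1d\Z$, by the theorem applied to the corresponding finite covering of $M$. We do not determine the optimal denominator for groups with torsion.
\end{enumerate}
\end{rem}

\subsection{The case of Dolbeault cohomology and of eigenspaces}

Let $X$ be a compact complex manifold, $\wt X\to X$ a Galois covering with group $\Gamma$, and $F$ a bounded complex of holomorphic vector bundles on $X$. For projective $X$ this covers all coherent sheaves, by way of their finite locally free resolutions. Choose Hermitian metrics. Let $h^q_{(2)}(\wt X,F)$ be the $\Gamma$-dimension of the space of square integrable harmonic forms in degree $q$ of the total Dolbeault complex of $F$ on $\wt X$.

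\begin{cor}\label{hodge}
Assume a) or b). Then all $h^q_{(2)}(\wt X,F)$ are integers, and in particular so are the $L^2$-Hodge numbers $h^q_{(2)}(\wt X,\Omega^p)$. For every decreasing sequence of normal subgroups $\Gamma_n$ of finite index with trivial intersection,
\[ h^q_{(2)}(\wt X,F)=\lim_{n\to\infty}\frac{\dim_\C\mathbb H^q(\Gamma_n\backslash\wt X,F)}{[\Gamma:\Gamma_n]}. \]
\end{cor}

\begin{proof}
The total Dolbeault complex is elliptic, and on a compact manifold the kernel of its Laplacian is the hypercohomology of $F$. Apply Theorems \ref{integral} and \ref{approx}(3), using Theorem \ref{special}(1) in case b).
\end{proof}

\begin{cor}\label{eigen}
Let $D$ be formally self-adjoint, and assume a) or b). Then the $L^2$-eigenvalues of $D$ on $\wt M$ form a closed discrete subset of the real line, and every eigenspace has integral $\Gamma$-dimension. In case a), each of these eigenvalues is also an eigenvalue on $M$ and an $L^2$-eigenvalue on the abelian covering $[\Gamma,\Gamma]\backslash\wt M$.
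\end{cor}

\begin{proof}
Apply Theorem \ref{integral} and Theorem \ref{approx}(2) to the operators $D-\mu$. For a subgroup $K$ of finite index, the latter shows that all $L^2$-eigenvalues lie in the spectrum of $D$ on one closed manifold. In case a) we may also take $K=\Gamma$ and $K=[\Gamma,\Gamma]$.
\end{proof}

\subsection{Bieberbach groups}

By a \emph{Bieberbach group} we mean a finitely generated torsion-free virtually abelian group. This class is closed under subgroups and finite products.

\begin{prop}\label{bieberbach}
Let $T$ be admissible over a Bieberbach group $Q$, and let $Q_0\cong\Z^k$ be a normal subgroup of finite index $d$. Then $\nu(T,\lambda_Q)$ is an integer. It equals $\nu(T,\Ind_{Q_0}^Q\xi)$ for almost all $\xi$ in the dual torus $Q_0^\vee$.
\end{prop}

\begin{proof}
The Fourier transform identifies $R:=\cO(Q_0)$ with the ring of real analytic functions on $Q_0^\vee$. This is a domain, and it is noetherian by Theorem \ref{frisch}. An ideal without common zero contains a unit $\sum f_i\bar f_i$, so the maximal ideals correspond to points. Their completed local rings are power series rings in $k$ variables. Hence $R$ is regular of dimension $k$.

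Since $Q_0$ is undistorted in $Q$, the ring $\cO(Q)$ is a crossed product of $R$ with the finite group $Q/Q_0$. It is therefore noetherian, and it has finite global dimension by Maschke's theorem \cite[7.5.6]{MR}. For a finitely generated right $\cO(Q)$-module $Y$ let $\rk Y$ be its rank over $R$, divided by $d$. This is additive in exact sequences.

Let $b$ be an $n\times n$ matrix over $\cO(Q)$. It acts on the right $R$-module $\cO(Q)^n\cong R^{dn}$ by a matrix of analytic functions, whose value at $\xi$ is $(\Ind\xi)(b)$. Outside the zero set of a non-zero analytic function, which has measure zero, this matrix has its generic rank. By Plancherel's theorem we get
\begin{equation}\label{rank}
\dim_Q\ker\lambda_Q(b)=\frac1d\int_{Q_0^\vee}\dim_\C\ker(\Ind\xi)(b)\,d\xi=\rk\coker b ,
\end{equation}
where the integrand is constant almost everywhere. For the matrix $b=a$ of Lemma \ref{schur}(1) this gives the last assertion.

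The module $\coker a$ has a finite resolution by finitely generated projective modules. Write these as $\coker(1-e_j)$ with idempotent matrices $e_j$ over $\cO(Q)\subseteq C^*_r(Q)$. By \eqref{rank} the rank of $\coker(1-e_j)$ is the $Q$-dimension of the image of $\lambda_Q(e_j)$, which is the trace of $e_j$. It is an integer by Theorem \ref{bc}. Hence so is $\nu(T,\lambda_Q)=\rk\coker a$.
\end{proof}

\subsection{Bieberbach quotients of special groups}

\begin{defn}
A group $G$ \emph{has enough Bieberbach quotients} if every subgroup of finite index contains a normal subgroup $K$ of $G$ such that $G/K$ is a Bieberbach group.
\end{defn}

This property passes to subgroups of finite index. It also passes to a retract $G'$ of $G$: given a subgroup of finite index in $G'$, choose $K$ inside its preimage under the retraction and intersect $K$ with $G'$.

\begin{lemma}\label{raag}
Right-angled Artin groups have enough Bieberbach quotients.
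\end{lemma}

\begin{proof}
Call a normal subgroup $N\subseteq A$ of finite index \emph{liftable} if for every subgroup $L$ containing $N$ with prime index $p$ there is a homomorphism $\phi:L\to\Z$ with $\phi^{-1}(p\Z)=N$.

Let $N$ be liftable and let $K$ be the kernel of $N\to H_1(N,\Q)$. Then $K$ is normal in $A$, and $N/K$ is free abelian of finite rank. Suppose that $g\in A$ has prime order $p$ in $A/K$. Then $g\notin N$, so $N$ has index $p$ in $L=\langle g\rangle N$. The corresponding $\phi$ vanishes on $K$, hence on $g^p$, but not on $g$. This is impossible, so $A/K$ is a Bieberbach group.

It remains to find a liftable subgroup inside any given normal subgroup $N'$ of finite index. We use induction on the number of vertices and the splitting \eqref{hnn}. Choose $N_1\subseteq N'\cap A_1$ liftable in $A_1$ and put
\[ N:=N'\cap r^{-1}(N_1). \]
Then $N\cap A_1=N_1=r(N)$. Let $L$ contain $N$ with prime index $p$.

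Suppose first that $L\cap gA_1g^{-1}\subseteq N$ for all $g\in A$. Then the map $L\to L/N\cong\Z/p$ is trivial on all vertex stabilizers for the action of $L$ on the Bass--Serre tree. So it factors through the fundamental group of the quotient graph \cite[I.5.4]{Se}. This group is free, hence the map lifts to $\Z$.

Otherwise, after conjugating $L$, there is $g\in L\cap A_1$ with $g\notin N$. Then $L=\langle g\rangle N$, and $r(L)=\langle g\rangle N_1$ contains $N_1$ with index $p$. Choose $\phi_1:r(L)\to\Z$ with $\phi_1^{-1}(p\Z)=N_1$. Then $\phi=\phi_1\circ r$ has the required property.
\end{proof}

\begin{lemma}\label{virtual}
Torsion-free virtually compact special groups have enough Bieberbach quotients.
\end{lemma}

\begin{proof}
Let $\Gamma$ be such a group. By Theorem \ref{special}(1) and Lemma \ref{raag} it has a normal subgroup $\Gamma_0$ of finite index $d$ with enough Bieberbach quotients. For normal subgroups $N\subseteq\Gamma$ of finite index consider the compact sets
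\[ Z_N:=\{g\in\wh\Gamma\setminus\overline{\Gamma_0}\mid g^d\in\overline N\}, \]
where the bar denotes closure in $\wh\Gamma$. They decrease with $N$, and their intersection is empty because $\wh\Gamma$ is torsion-free. So $Z_N$ is empty for all sufficiently small $N\subseteq\Gamma_0$.

For such an $N$ choose $K_0\subseteq N$, normal in $\Gamma_0$, such that $\Gamma_0/K_0$ is a Bieberbach group. Let $K$ be the intersection of the finitely many $\Gamma$-conjugates of $K_0$. Then $\Gamma_0/K$ embeds in a finite product of Bieberbach groups, so it is one itself. Suppose that $g\in\Gamma$ has finite order modulo $K$. As $g^d\in\Gamma_0$, we get $g^d\in K\subseteq N$. Since $Z_N$ is empty, $g$ lies in $\Gamma_0$, and hence in $K$. Thus $\Gamma/K$ is a Bieberbach group.
\end{proof}

\subsection{Proof of Theorem \ref{integral}}

In both cases $\Gamma$ has a subgroup $\Gamma_0$ of finite index which embeds in a right-angled Artin group, and in particular $\Gamma$ is residually finite. There are normal subgroups $K_n$ of $\Gamma$, contained in $\Gamma_0$, such that each $Q_n=\Gamma/K_n$ is a Bieberbach group and each $g\neq1$ lies in only finitely many $K_n$. In case a) we take $\Gamma_0=\Gamma$, apply Lemma \ref{raag} to the ambient group, and intersect with $\Gamma$. In case b) we apply Lemma \ref{virtual}.

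Let $T$ be as in Lemma \ref{reduction}. Theorem \ref{approx}(2) and Lemma \ref{schur}(3) give
\[ \nu(T,\lambda_\Gamma)\leq\liminf_n\nu(T,\lambda_{Q_n})\leq\limsup_n\nu(T,\lambda_{Q_n})\leq\nu(T,\lambda_\Gamma). \]
By Proposition \ref{bieberbach} the numbers $\nu(T,\lambda_{Q_n})$ are integers. So $\nu(D,\lambda_\Gamma)$ is an integer, and it equals $\nu(T,\lambda_{Q_n})$ for large $n$. Fix such an $n$ and let $N$ be the preimage in $\Gamma$ of a free abelian normal subgroup of finite index in $Q_n$. The last assertion of Proposition \ref{bieberbach} provides $\xi$. \qed

\end{document}
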